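\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ho}{\mathbb{H}^3}
\newcommand{\SLC}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\slo}{\mathfrak{sl}_2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ne}{\mathcal{N}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
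\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Rigidity of holomorphic curves in compact quotients $\SLC/\Lambda$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible compact curve in a compact quotient $\SLC/\Lambda$ can be deformed only by left translations. Nothing is assumed about the genus, the singularities, or the fundamental group of the curve. It follows that, up to translation, each quotient contains finitely many curves of bounded area. The proof compares two estimates for the energy of harmonic maps along a fibre of the Riemann-Hilbert map. It relies on the positivity of Hodge bundles, special cube complexes, and the Donaldson functional.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Sigma$ is a closed oriented surface of genus at least two, $\T$ is its Teichm\"uller space, and $G=\SLC$. An $\slo$-system is a pair $(X,A)$, where $X\in\T$ and $A$ is a traceless $2\times2$ matrix of holomorphic 1-forms on $X$. The Riemann-Hilbert map $\RH$ sends a system, taken up to conjugation, to the conjugacy class of the monodromy of $d+A$.

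Its fibres have the following description. A representation $\rho:\pi_1(\Sigma)\to G$ defines a flat bundle $E_X$ on each $X\in\T$, whose holomorphic sections are the $\rho$-equivariant holomorphic maps $\Psi:\wt X\to\C^2$. Set
$$
\T_\rho=\{X\in\T:\ E_X\text{ is holomorphically trivial}\}.
$$
For $X\in\T_\rho$, a basis $(\Psi_1,\Psi_2)$ of sections with determinant one gives a map and a system
\begin{equation}\label{eq-dict}
F=(\Psi_1,\Psi_2)^{-1}:\wt X\to G,\qquad d(\Psi_1,\Psi_2)=(\Psi_1,\Psi_2)A.
\end{equation}
For irreducible $\rho$ this identifies $\T_\rho$ with $\RH^{-1}(\rho)$. If $\rho$ takes values in a lattice $\Lambda$, then $F$ descends to a holomorphic map $f:X\to G/\Lambda$. Every holomorphic map $X\to G/\Lambda$ arises in this way, and a change of basis moves $f$ by a left translation.

\subsection{Rigidity of curves}
Let $\Lambda<G$ be a cocompact lattice. The threefold $G/\Lambda$ contains no complex hypersurface \cite{h-m}. Whether it contains curves of genus at least two was asked by Huckleberry-Winkelmann \cite{h-w} and Ghys \cite{ghys}. A first example was found by Biswas-Dumitrescu-Heller-Heller \cite{b-d-h-h}, and Lin-Markovi\'c \cite{l-m} proved that such curves exist in every compact quotient. Our main result says that none of the curves moves.

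\begin{theorem}\label{thm-main}
Let $\Lambda<G$ be a cocompact lattice, and let $\sC\subset G/\Lambda$ be an irreducible compact curve. Then the set $G\cdot\sC$ of its left translates is a connected component of the Barlet space of compact 1-cycles in $G/\Lambda$.
\end{theorem}

\begin{remark}
For curves of genus two, rigidity up to translation is due to Calsamiglia-Deroin-Heu-Loray \cite{c-d-h-l}. They showed that $\RH$ is a local diffeomorphism on irreducible systems in genus two, and that it is not in any higher genus. Biswas-Dumitrescu \cite{b-d} proved that $\RH$ is generically an immersion, and Markovi\'c-To\v si\'c \cite{m-t} described the locus where it is. These results leave the higher genus case open, because the curves in $G/\Lambda$ lie in countably many fibres of $\RH$, which need not be generic. Our proof is global, and it makes no claim about infinitesimal rigidity.
\end{remark}

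We measure areas in $G/\Lambda$ with a right invariant Hermitian metric.

\begin{theorem}\label{thm-count}
For every cocompact lattice $\Lambda$ and every $a>0$, the irreducible curves of area at most $a$ in $G/\Lambda$ are translates of finitely many curves. Moreover, there is a countable list of compact Riemann surfaces which contains the normalisation of every irreducible curve in every compact quotient of $G$.
\end{theorem}

\begin{remark}
The canonical bundle of $G/\Lambda$ is trivial, and the first statement is an analogue, in all genera, of the finiteness conjectured by Clemens for rational curves on a general quintic. The curves constructed in \cite{l-m} are dense in the moduli space of every large genus, so the list in the second statement is infinite.
\end{remark}

\subsection{The fibres of the Riemann-Hilbert map}
We say that a system is \emph{ramified} if near some point the map $F$ factors through $z\mapsto z^k$ with $k\ge2$. When the monodromy lies in a lattice, this means that the map from $X$ to the normalisation of $f(X)$ is ramified. Equivalently, the system is the pullback of another system by a ramified covering. It was observed in \cite{c-d-h-l} that moving the branch points then produces a positive dimensional fibre of $\RH$. Over lattice valued representations nothing else does.

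\begin{theorem}\label{thm-fibre}
Let $\rho:\pi_1(\Sigma)\to G$ be a non-elementary representation, not necessarily faithful, with values in a cocompact lattice. A system with monodromy $\rho$ is an isolated point of $\RH^{-1}(\rho)$ if and only if it is not ramified.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-count}]
Let $\mathcal C$ be an irreducible component of the Barlet space which contains an irreducible curve. Over a connected, dense, Zariski open set $\mathcal C^0\subset\mathcal C$, the curves are irreducible and their normalisations form a smooth family. The monodromy of this family of maps is locally constant.

If the monodromy is non-elementary, then $\mathcal C^0$ lies in one orbit by Theorem \ref{thm-fibre}. Otherwise, after an unramified covering of the curves, the monodromy lies in a maximal torus $T<G$. Both summands of the trivial bundle $E_X=L\oplus L^{-1}$ are then trivial, so a translate of $F$ takes values in $T$. Hence the curves are translates of the elliptic curve $T/(T\cap\Lambda)$, and again $\mathcal C^0$ lies in one orbit.

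The area of the translate by $g$ is a constant multiple of $\|\Ad_gA\|^2_{L^2}$. This function is proper on $G$ in the first case, since $A$ is irreducible, and it is proper on $G/T$ in the second. So the orbit is closed, and it equals $\mathcal C$. This proves Theorem \ref{thm-main}.

By Bishop's theorem the cycles of area at most $a$ form a compact set, which meets finitely many components. By Mostow rigidity there are countably many conjugacy classes of cocompact lattices. Theorem \ref{thm-count} follows.
\end{proof}

\subsection{The strategy}
Since $G/\Lambda$ is not K\"ahler, the area need not stay bounded in a family of curves, and the surface swept out by the family need not be closed. We therefore follow a hypothetical family to infinity in $\T$. Let $W(X)$ be the energy of the $\rho$-equivariant harmonic map $\wt X\to\Ho$, and suppose that $\T_\rho$ contains a curve $B$ through an unramified system.
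\vskip .1cm
\noindent\textbf{Step 1: The energy grows exponentially along $B$.} Classes in $H^1(\Lambda',\R)$, where $\Lambda'<\Lambda$ has finite index, give holomorphic sections of a dual Hodge bundle over $B$, of norm $O(\sqrt W)$. We show that for suitable $\Lambda'$ the associated semipositive line bundle is big on the Zariski closure of $B$. This yields a uniformly strictly subharmonic function bounded above by a multiple of $\log W$. The choice of $\Lambda'$ uses Agol's theorem \cite{agol} and the Corlette-Simpson classification \cite{c-s}.
\vskip .1cm
\noindent\textbf{Step 2: The energy grows polynomially along $B$.} The map $F$ projects to a critical point of a functional of the form ``energy minus volume'', familiar from Bryant's surfaces \cite{bryant}, and the critical value is constant along $B$. Comparing with the harmonic map bounds $W$ in terms of $\log\|A\|$. We then bound $\log\|A\|$ in terms of $\sqrt W$, by applying a \L ojasiewicz inequality to a primitive of the Goldman form.

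The relation between the Goldman form and the canonical form of $T^*\T$, on which Step 2 rests, also plays a central role in \cite{l-m}.

\subsection{Organisation of the paper}
Section \ref{sec-two} states the two growth estimates and derives Theorem \ref{thm-fibre}. Section \ref{sec-liouville} concerns the primitive of the Goldman form. Step 1 occupies Sections \ref{sec-free}--\ref{sec-exp}, and Step 2 occupies Sections \ref{sec-harm} and \ref{sec-poly}. The letters $C,c,K$ denote positive constants which may change from line to line.

\section{The two growth estimates}\label{sec-two}

In this section we prove Theorem \ref{thm-fibre}, assuming one lemma and two propositions.

\subsection{Reductions}
A ramified system with non-elementary monodromy is pulled back from a surface of genus at least two. Moving a branch point changes $X$, by the theorem of de Franchis, so the system is not isolated. It remains to prove the converse.

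We may replace $\Lambda$ by a subgroup of finite index and $\Sigma$ by the corresponding cover, because $\T$ embeds in the Teichm\"uller space of the cover and being ramified is a local property of $F$. By Agol's theorem \cite{agol}, which builds on \cite{k-m} and \cite{haglund-wise}, we assume from now on that $\Lambda$ is torsion free and that $\Lambda=\pi_1(\sN)$, where $\sN$ is a compact cube complex with a local isometry to the Salvetti complex $\sS$ of a right-angled Artin group. We fix a non-elementary $\rho:\pi_1(\Sigma)\to\Lambda$.

\begin{lemma}\label{lemma-closed}
The set $\T_\rho$ is a closed analytic subset of $\T$.
\end{lemma}

Suppose that $X_0\in\T_\rho$ is not isolated. Cutting by hyperplanes in a Bers embedding, we find a closed irreducible analytic curve in $\T_\rho$ through $X_0$. Let $B$ be its normalisation, so that $B\to\T$ is proper. We denote points of $B$ by the corresponding Riemann surfaces.

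\subsection{Chains}
Let $\M$ be the moduli space of curves with level three structure, and let $M\subset\M$ be the Zariski closure of the image of $B$. Choose a smooth, affine, dense open set $M^0\subset M$ over which the universal curve embeds in $M^0\times\PP^N$ and admits a morphism $x$ to $\PP^1$ which is non-constant on every fibre. Embed $M^0$ as a closed subvariety of an affine space and put $\|m\|=2+|m|$.

\begin{definition}
A \emph{chain} is a sequence $X_1,X_2,\dots$ in $B$, with images $m_n\in M^0$, such that $d_\T(X_n,X_{n+1})\le C$ and $\|m_n\|\le e^{Cn}$ for some $C$.
\end{definition}

The energy is quasi-invariant under quasiconformal maps, so $W(X_n)\le e^{Cn}$ along any sequence with bounded steps.

\begin{proposition}\label{prop-exp}
If the system on $X_0$ is not ramified, there is a chain with $W(X_n)\ge e^{cn}$ for all large $n$.
\end{proposition}

\begin{proposition}\label{prop-poly}
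For every chain there is $K$ such that $W(X_n)\le n^K$ for all $n\ge2$.
\end{proposition}

Together the two propositions show that the system on $X_0$ is ramified, which proves Theorem \ref{thm-fibre}.

\section{Preliminaries on the Liouville form}\label{sec-liouville}

Let $\mathcal A\to\M$ be the algebraic vector bundle of pairs $(X,A)$. Locally we regard $A$ as a flat connection form on the fixed surface $\Sigma$. A tangent vector $v$ then gives a variation $\delta_vA$, whose class in $H^1(\Sigma,\Ad)$ is $d\RH(v)$ up to sign. Define
$$
\lambda(v)=\int_\Sigma\tr(A\wedge\delta_vA).
$$
We have $(\delta_vA)^{0,1}=\mu A$, where $\mu$ is the Beltrami differential of $v$ (see \cite{m-t}). So $\lambda(v)$ is the pairing of $\mu$ with the quadratic differential $\tr A^2$, and $\lambda$ is an algebraic 1-form on $\mathcal A$. The form $A$ is closed for the adjoint connection, so by Stokes' theorem
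\begin{equation}\label{eq-basic}
d\RH(v)=0\ \Longrightarrow\ \lambda(v)=0.
\end{equation}
Finally, $d\lambda$ is twice the pullback of the Goldman form.

\subsection{The residue of $\lambda$}

\begin{lemma}\label{lemma-res}
Let $X_u\in\T$ and $\rho_u:\pi_1(\Sigma)\to G$ depend holomorphically on $u$ in a disc $\Delta$. Suppose that the flat bundle $E_u$ on $X_u$ is holomorphically trivial for $u\ne0$, and that $\oint\lambda=0$ on small circles around $0$. Then $E_0$ is holomorphically trivial.
\end{lemma}

\begin{proof}
Write the flat connections as $d+a_u$ on $\Sigma\times\C^2$, smoothly in $u\in\Delta$. Over a circle $|u|=\epsilon$, a gauge transformation $\phi:\Sigma\times S^1\to G$ carries $a_u$ to a system $A_u$. The transformation law of the Chern-Simons functional on $\Sigma\times S^1$ gives
$$
\oint\lambda-\oint\!\!\int_\Sigma\tr(a\wedge\delta a)=\pm8\pi^2\deg\phi.
$$
Components along $S^1$ do not contribute, since the connections are flat along $\Sigma$. The second term tends to zero with $\epsilon$, so $\deg\phi=0$.

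After shrinking $\Delta$, choose a holomorphic family of line bundles $N_u$ on $X_u$ of degree $\mathrm{genus}(\Sigma)-1$ and without cohomology. The determinant of cohomology of $E_u\otimes N_u$ has a canonical holomorphic section, which vanishes exactly where $H^0(E_u\otimes N_u)\neq0$. By the index theorem for families, its order at $u=0$ is, up to sign, the second Chern number of $E$ relative to the trivialisation over the circle. This number is $\pm\deg\phi$. Thus $H^0(E_0\otimes N_0)=0$.

By semicontinuity $E_0$ has two independent sections, and their determinant is a constant. If it is zero, they span a line subbundle of positive degree, and then $H^0(E_0\otimes N_0)\neq0$ by Riemann-Roch. So the determinant is not zero, and $E_0$ is trivial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma-closed}]
The set $\T^+_\rho=\{X:\ h^0(E_X)\ge2\}$ is closed and analytic. By the last paragraph, $\T_\rho^+\setminus\T_\rho$ is locally its analytic subset where $H^0(E_X\otimes N)\ne0$. If a point of this subset lay in the closure of $\T_\rho$, it would be the centre of a holomorphic disc otherwise contained in $\T_\rho$. On this disc $\lambda=0$ by \eqref{eq-basic}, which contradicts Lemma \ref{lemma-res}. So $\T_\rho$ is open and closed in $\T^+_\rho$.
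\end{proof}

\subsection{The form $\lambda$ transverse to $B$}\label{subsec-Z}
Let $\wh B$ be the principal $G$-bundle over $B$ of bases as in \eqref{eq-dict}, and let $Z$ be the Zariski closure of its image in $\mathcal A$. The kernel of $d\RH$ is defined by algebraic equations, because the isomonodromy foliation is algebraic \cite[\S8]{simpson-2}. So there is a $G$-invariant, smooth, dense Zariski open set $Z^0\subset Z$ lying over $M^0$, consisting of irreducible systems, on which $d\RH$ has constant rank. The fibres of $\wh B$ lie in $Z^0$ over the complement of a discrete subset of $B$.

\begin{lemma}\label{lemma-cycle}
There is a linear functional $\zeta$ on $H^1(\Sigma,\Ad\rho)$ such that $\lambda(v)=\zeta(d\RH(v))$ for every $z\in\wh B$ lying in $Z^0$ and every $v\in T_zZ^0$.
\end{lemma}

\begin{proof}
The local fibres of $\RH$ foliate $Z^0$. Both $\lambda$ and $d\lambda$ are annihilated by vectors tangent to the leaves, so $\lambda$ descends to the local leaf spaces. These are immersed in the character variety. Hence the subspace $d\RH(T_zZ^0)$, and the functional induced on it by $\lambda$, are locally constant along a leaf. The part of $\wh B$ lying in $Z^0$ is connected and maps into one leaf. Extend the functional linearly.
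\end{proof}

\section{Free quotients and constant periods}\label{sec-free}

Let $X_t$, $t\in\Delta$, be a holomorphic family of compact Riemann surfaces with underlying surface $S$. We call a class in $H^1(S,\C)$, or in $H^1(S,\C_\chi)$ for a unitary character $\chi$, \emph{static} if its $(1,0)$-part does not depend on $t$. This is a transcendental condition on the family. We show that for classes coming from a free group it can be upgraded to an algebraic one. Varying the character is an idea of Green-Lazarsfeld \cite{g-l}, and using the de Rham algebraic structure on characters is an idea of Simpson \cite{simpson-1}.

\begin{lemma}\label{lemma-free}
Let $\varphi:\pi_1(S)\to\mathbb F$ be a homomorphism to a finitely generated free group, with $\dim\varphi^*H^1(\mathbb F,\R)\ge2$. Suppose that all classes in $\varphi^*H^1(\mathbb F,\C_\chi)$ are static, for every character $\chi$ of $\mathbb F$ of finite order. Then $\varphi^*H^1(\mathbb F,\R)$ is contained in a rational Hodge substructure of $H^1(X_0)$ consisting of static classes.
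\end{lemma}

Identify $\Hom(\pi_1(S),\C^*)$ with the algebraic group $\Pic^\natural(X_0)$ of line bundles with connection, which is an extension of $\Pic^0(X_0)$ by a vector space. A character $\chi$ defines a holomorphic line bundle $L_t$ on $X_t$. Where $L_t$ is non-trivial, the spaces $F^1_t=H^0(X_t,K_{X_t}\otimes L_t)$ form a holomorphic subbundle of $H^1(S,\C_\chi)$. Let $U\subset\Pic^\natural(X_0)$ be the set where $L_0$ is non-trivial, and let
$$
U'=\{\chi\in U:\ \text{some non-zero class lies in $F^1_t$ for all $t$ near $0$}\}.
$$
Let $\mathbb T=\varphi^*\Hom(\mathbb F,U(1))$, and let $P\subset\Pic^0(X_0)$ be the Zariski closure of its image. Denote by $\mathfrak p\subset H^1(S,\R)$ the Hodge substructure which corresponds to $P$, and by $\mathbb T_P=\exp(i\mathfrak p)$ the torus of unitary characters lying over $P$. Since $\mathfrak p$ is symplectic and contains the isotropic subspace $\varphi^*H^1(\mathbb F,\R)$, we have $\dim_\R\mathbb T_P\ge4$.

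\subsection{Passing to non-unitary characters}

\begin{claim}\label{claim-U}
If $\chi_0\in\mathbb T_P$ and $a\in\mathfrak p$, and if $\chi_0e^a\in U$, then $\chi_0e^a\in U'$.
\end{claim}

\begin{proof}
A line bundle with connection extends uniquely and algebraically to each infinitesimal neighbourhood of $X_0$ in the family. So the classes which lie in $F^1_t$ to order $n$ at $t=0$ form the kernel of a map of algebraic vector bundles on $U$. These kernels decrease with $n$, hence $U'$ is Zariski closed in $U$.

Choose $b_1,b_2\in\varphi^*H^1(\mathbb F,\R)$ and $\alpha,\beta\in\pi_1(S)$ with $b_1(\alpha)b_2(\beta)\ne b_1(\beta)b_2(\alpha)$. As $\mathbb F$ is free, $b_2$ deforms to a cocycle for the character $e^{i\epsilon b_1}$, and for small $\epsilon\neq0$ the value of this cocycle on $[\alpha,\beta]$ is not zero. Coboundaries vanish on commutators. So $\varphi^*H^1(\mathbb F,\C_\chi)\ne0$ for $\chi$ outside a proper real analytic subset. For such $\chi$ of finite order, either the $(1,0)$-part or the conjugate of the $(0,1)$-part of a non-zero static class shows that $\chi$ or $\chi^{-1}$ lies in $U'$.

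Let $\mathbf G$ be the Zariski closure of $\mathbb T$ in $\Pic^\natural(X_0)$. It is a connected algebraic group, so it is irreducible and stable under inversion. Therefore $\mathbf G\cap U\subset U'$. The group $\mathbf G$ is an extension of $P$ by a vector space, so torsion points of $P$ lift to torsion points of $\mathbf G$. These are the torsion points of $\mathbb T_P$. Thus $\mathbf G$ contains $\mathbb T_P$, and hence its complexification.
\end{proof}

\subsection{Proof of Lemma \ref{lemma-free}}
Fix $a\in\mathfrak p$. We show that it is static by counting zeros of a twisted 1-form in two ways. We shrink $\Delta$ as needed, independently of the large parameter $R$.

Identify each $\Pic^0(X_t)$ with the torus of unitary characters. The line bundle of $\chi=\chi_0e^{Ra}$ is then
\begin{equation}\label{eq-Lt}
L_t=\chi_0\exp\big(R(a^{0,1}_t-a^{1,0}_t)\big).
\end{equation}
The second factor is a $CR$-Lipschitz function of $t$, so its image is covered by $CR^2/\epsilon^2$ balls of radius $\epsilon$. Since $\dim_\R\mathbb T_P\ge4$, we can choose $\chi_0\in\mathbb T_P$ such that every $L_t$ is at distance at least $c/R$ from the trivial bundle. By Claim \ref{claim-U} and analytic continuation, there is a non-zero class in $H^1(S,\C_\chi)$ which is represented on every $X_t$ by a holomorphic form $\omega_t$. Scale it so that the smallest norm of a representing cocycle on a fixed generating set is one.

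Regard $\omega$ as a holomorphic relative 1-form on the universal cover of the family. Its periods represent the class, so $\sup|\omega|\ge c$ on a fixed compact set. We claim that $|\omega|\le e^{CR}$ on any fixed compact set. Indeed, the class has a smooth representative $\eta$ with this bound, and $\omega_t=\eta+dg_t$, where $g_t$ is a section of $L_t$ with $\bar\partial g_t=-\eta^{0,1}$. The identification of $L_t$ with the unitary bundle \eqref{eq-Lt} distorts norms by at most $e^{CR}$, and on the unitary bundle
$$
\|g_t\|_{L^2}+\|dg_t\|_{L^2}\le CR\,\|\bar\partial g_t\|_{L^2}.
$$
This proves the upper bound. By Jensen's formula, the zero divisor $D$ of $\omega$ has area at most $CR$ over a smaller disc.

On the other hand, $D$ is a multisection of fixed degree, and $L_t=K_{X_t}^{-1}(D_t)$. So, up to a fixed smooth term, $L_t$ is the sum of the Abel-Jacobi images of the points of $D_t$. The Dirichlet integral of $t\mapsto L_t$ is therefore at most $C(1+\operatorname{area}D)\le CR$. By \eqref{eq-Lt} it equals $R^2$ times the Dirichlet integral of $t\mapsto a_t^{0,1}-a_t^{1,0}$. Letting $R\to\infty$ shows that $a$ is static. \qed

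\section{Periods determine an unramified curve}\label{sec-isol}

For a normal subgroup $\Lambda'<\Lambda$ of finite index, let $\Sigma'\to\Sigma$ be the cover with group $\rho^{-1}(\Lambda')$. Let $\Ne(\Lambda')\subset\T$ be the set of $X$ for which every class in $\rho^*H^1(\Lambda',\R)\subset H^1(\Sigma',\R)$ has the same $(1,0)$-part as it has for $X_0$. This is an analytic set containing $X_0$. The aim of this section is the following statement.

\begin{proposition}\label{prop-isol}
If the system on $X_0$ is not ramified, then $X_0$ is an isolated point of $\Ne(\Lambda')$ for some $\Lambda'$.
\end{proposition}

\subsection{Cocycles on cube complexes}
The edges of a cube complex with a local isometry to $\sS$ are oriented and labelled by the generators of the Artin group. An \emph{$a$-cocycle} is a real 1-cocycle supported on the edges labelled $a$. The hyperplanes dual to these edges are disjoint, and the $a$-cocycles are exactly the pullbacks of cochains on their dual graph.

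We use the canonical completion of Haglund-Wise \cite{haglund-wise}. Let $\sY\to\sS$ be a local isometry with $\sY$ compact. The edges labelled $a$ form circles and arcs, counting a vertex with no such edge as an arc. Close each arc with a new edge. The result is the 1-skeleton of a finite cover of $\sS$ which contains $\sY$ and has the same vertices.

Every $a$-cocycle of $\sY$, extended by zero, is an $a$-cocycle of the completion. To see this, let $b$ be another generator commuting with $a$. If one vertex of a $b$-arc has an outgoing $a$-edge in $\sY$, then all its vertices do, and these edges are dual to one hyperplane of $\sY$. So opposite $a$-edges of a square in the completion are either both new, or both old and dual to the same hyperplane of $\sY$.

Each $w\in\Lambda\setminus\{1\}$ has a combinatorial axis in $\wt\sN$ \cite{haglund-2}. Let $\ell(w)$ be its translation length.

\begin{lemma}\label{lemma-long}
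For each $w\neq1$ there is a cover $\sS'\to\sS$ of degree at most $C\ell(w)$ with the following property. A loop freely homotopic to $w$ has a closed lift to $\sS'$, and on this lift some cocycle $\kappa$ takes the value $\ell(w)$. Here $\kappa$ is a sum over the labels $a$ of $a$-cocycles, and $|\kappa|\le1$ on every edge.
\end{lemma}

\begin{proof}
Each vertex of the convex hull of the axis lies on a geodesic between two points of the axis. Since $\wt\sN$ is Gromov hyperbolic, the hull lies in a uniform neighbourhood of the axis. So its quotient $\sY$ by $w$ has at most $C\ell(w)$ vertices. Every hyperplane of the hull crosses the axis exactly once. Give an oriented edge the value $1$ if it crosses its hyperplane in the same direction as the axis does. Now pass to the completion of $\sY$ and extend by zero.
\end{proof}

Fix a map $\Sigma\to\sN\to\sS$ inducing $\rho$. A finite cover $\sS'$ pulls back to a possibly disconnected cover of $\Sigma$, and a cocycle $\kappa$ on $\sS'$ pulls back to a class $\rho^*\kappa$ on that cover.

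\begin{lemma}\label{lemma-rank}
Suppose that an $a$-cocycle on $\sS'$ has non-zero class on a component $\Sigma'$ of the pullback. Then there are a finite cover $\sS''\to\sS'$, and a component $\Sigma''\to\Sigma'$ of its pullback, on which the classes of the $a$-cocycles span a space of dimension at least two.
\end{lemma}

\begin{proof}
The non-elementary group $\Gamma=\rho(\pi_1(\Sigma'))$ acts on the tree dual to the $a$-hyperplanes of $\wt\sN$, and by assumption some element acts hyperbolically. A non-trivial element of $\Lambda$ preserves only finitely many hyperplanes, because its axis is uniformly close to each of them. So if a subgroup of $\Gamma$ fixes an end of the tree, its commutators, which fix rays, are trivial. Hence $\Gamma$ preserves no end and no pair of ends, and it contains a free group $H$ of rank two acting freely on the tree \cite{c-m}.

The group $H$ is undistorted in $\Lambda$, hence quasiconvex. It therefore acts cocompactly on a convex subcomplex of $\wt\sN$ containing the base point \cite{haglund-1}. Let $\sY$ be the quotient. As $H$ acts freely on the tree, the dual graph of the $a$-hyperplanes of $\sY$ has fundamental group $H$. So the $a$-cocycles of $\sY$ span $H^1(H,\R)$, and they extend to the completion. Take for $\sS''$ a common based cover of $\sS'$ and this completion.
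\end{proof}

\subsection{Passing to an algebraic family}
Suppose that $X_0$ is isolated in no $\Ne(\Lambda')$. The germs of these sets at $X_0$ decrease with $\Lambda'$, so they stabilise. Hence there is a non-constant holomorphic disc $\Delta\to\T$, centred at $X_0$, along which all classes pulled back from finite index subgroups of $\Lambda$ are static. The same then holds for classes twisted by characters of finite order.

Let $M_1$ be the Zariski closure of the image of $\Delta$ in $\M$, and let $M_2\to M_1$ be a resolution which is an isomorphism over the smooth locus. The disc lifts to $M_2$, and we take its centre as the base point. The group $\pi_1(M_2)$ acts on conjugacy classes of representations through the mapping class group.

\begin{claim}\label{claim-orbit}
The orbit of $\rho$ under $\pi_1(M_2)$ is finite.
\end{claim}

\begin{proof}
Let $\kappa$ be an $a$-cocycle on a finite cover of $\sS$. We first show that the $(1,0)$-part of $\rho^*\kappa$ is constant on the whole universal cover of $M_2$. Consider a component on which the class is not zero, and pass to the cover $\Sigma''$ of Lemma \ref{lemma-rank}. Apply Lemma \ref{lemma-free}, with $\mathbb F$ the fundamental group of the dual graph. It shows that the Jacobians of the covers $X''_t$, $t\in\Delta$, contain a fixed abelian variety $P$ whose Hodge structure contains our class.

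The covers $X''$ form an algebraic family over a finite \'etale cover of $\M$. The homomorphisms from $P$ to their Jacobians are parametrised by countably many schemes which are finite over $\M$. The disc lifts to one of them, and the Zariski closure of the lift maps finitely onto $M_1$. At a general point of $\Delta$ this map is \'etale and $M_1$ is smooth. So the homomorphism from $P$ persists over an open subset of $M_2$. The $(1,0)$-part of the class is constant there, and by analytic continuation it is constant on the universal cover.

In particular the Hodge norm is constant, and the same is true when $\kappa$ is a sum of $a$-cocycles with different labels. Thus
\begin{equation}\label{eq-norm}
\|\rho_1^*\kappa\|_{X_0}=\|\rho^*\kappa\|_{X_0}
\end{equation}
for every $\rho_1:\pi_1(\Sigma)\to\Lambda$ in the orbit. The two sides are $L^2$ norms of harmonic forms on the two covers of $X_0$ pulled back from $\sS'$.

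Fix $\gamma\in\pi_1(\Sigma)$, and apply Lemma \ref{lemma-long} to $w=\rho_1(\gamma)$ if $w\neq1$. The class $\rho^*\kappa$ is represented by a uniformly bounded form on a cover of degree at most $C\ell(w)$, so its norm is at most $C\sqrt{\ell(w)}$. By the mean value inequality, the integral of a harmonic form over a lift of $\gamma$ is at most $C_\gamma$ times its $L^2$ norm, on any cover of $X_0$. Now \eqref{eq-norm} gives $\ell(w)\le C_\gamma\sqrt{\ell(w)}$. So $\tr\rho_1(\gamma)$ takes finitely many values on the orbit. Finitely many traces determine an irreducible representation up to conjugation, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop-isol}}
We show that the system on $X_0$ is ramified. Let $\mathcal X\to M_2$ be the family of curves. The image of $\rho$ has trivial centraliser in $\mathrm{PSL}_2(\C)$, so by Claim \ref{claim-orbit} the projectivisation of $\rho$ extends to a finite index subgroup of $\pi_1(\mathcal X)$. By Selberg's lemma the extension lifts to $G$ on a further subgroup of finite index. Replace $\mathcal X$ by the corresponding cover. It is again a smooth family of curves, and its fibres are unramified covers of the old ones.

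We use the theorem of Corlette-Simpson \cite{c-s}, as extended by Loray-Pereira-Touzet \cite[Corollary B]{l-p-t}. \emph{A representation to $G$ of the fundamental group of a smooth quasi-projective variety, which is not virtually abelian, projectively factors through a morphism to an orbicurve, or through a morphism to a polydisk Shimura modular orbifold with one of its tautological representations.}

In the second case, since $\rho$ is not unitary, there is a non-constant $\rho$-equivariant holomorphic map from $\wt X_0$ to a round disc in $\PP^1$. It defines a line subbundle of $E_{X_0}$ whose degree is a positive multiple of the hyperbolic area of the map. A trivial bundle has no such subbundle.

So there are non-constant maps $p_t:X_t\to O$ to a fixed orbicurve, through which the projectivisation of $\rho$ factors. If $p_0$ were an orbifold covering, then by the Riemann-Hurwitz formula all $p_t$ would be, and $X_t$ would not vary. So $p_0$ has a critical point in an orbifold chart. The orbicurve has infinite fundamental group, so it is finitely covered by a compact Riemann surface. Passing to finite covers, we get an unramified cover $X$ of $X_0$ and a ramified map $p:X\to X^\flat$ of compact Riemann surfaces, such that $E_X$ is the pullback of a flat bundle on $X^\flat$.

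The Galois group of the Galois closure of $p$ acts on the pullback of $E_X$, which is a trivial bundle. The stabiliser of a point acts trivially on the fibre over that point, so it fixes all holomorphic sections. Hence $\Psi_1$ and $\Psi_2$ factor through $p$ near a critical point of $p$, and the system is ramified. \qed

\section{Proof of Proposition \ref{prop-exp}}\label{sec-exp}

Take $\Lambda'$ from Proposition \ref{prop-isol}. Let $b\in H=H^1(\Sigma',\C)^{\oplus j}$ be the vector formed by a basis of $\rho^*H^1(\Lambda',\R)$. Let $\M'\to\M$ be the finite cover which parametrises the covers $X'\to X$ with a level three structure on $X'$. Then $H$ is a variation of Hodge structure of weight one on $\M'$. Put $V=H/F^1$.

Over $\T$, the vector $b$ gives a nowhere vanishing holomorphic section $e$ of $V$. Pulling back fixed closed 1-forms on $\Ho/\Lambda'$ by the harmonic map shows that
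\begin{equation}\label{eq-e}
\|e(X)\|^2\le C\,W(X).
\end{equation}
Let $\PP(V)$ be the bundle of lines in $V$, and let $Y\subset\PP(V)$ be the Zariski closure of the image of $B$ under $X\mapsto[e(X)]$. Let $Q$ be the dual of the tautological line bundle, and let $\Omega$ be the curvature form of its Hodge metric.

\subsection{The bundle $Q$ is big on $Y$}
Working over $\T$, let $\varpi:\PP(V)\to\PP(H)$ send a line in $V$ to the line in $H^{0,1}$ which represents it. If $\hat v\in H^{0,1}$ represents a holomorphic section $v$ of $V$ along a curve, then $\partial\hat v\in H^{0,1}$ and $\bar\partial\hat v\in H^{1,0}$, and Griffiths' curvature formula reads
$$
\partial\bar\partial\log\|v\|^2=\frac{\|(\partial\hat v)^\perp\|^2+\|\bar\partial\hat v\|^2}{\|v\|^2},
$$
where $\perp$ denotes the component orthogonal to $\hat v$. So $\Omega\ge0$, and the kernel of $\Omega$ is the kernel of $d\varpi$.

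\begin{claim}\label{claim-big}
The form $\Omega$ is positive definite at some smooth point of $Y$.
\end{claim}

\begin{proof}
Otherwise $\varpi|_Y$ has positive dimensional fibres at a dense set of points. Let $y_0=[e(X_0)]$ and $l_0=\varpi(y_0)$. Near $(y_0,l_0,\bar l_0)$ consider the complex analytic set
$$
\{(y,l,l')\in Y\times\PP(H)\times\PP(H):\ l'\subset F^1_y,\ \ y=l\bmod F^1_y\}.
$$
Its fibre over $(l,\bar l)$ is the fibre of $\varpi|_Y$ over $l$. By upper semicontinuity of the fibre dimension, the fibre of $\varpi|_Y$ through $y_0$ has positive dimension at $y_0$. This fibre projects injectively into $\Ne(\Lambda')$, which contradicts the choice of $\Lambda'$.
\end{proof}

Compactify $\M'$ by a simple normal crossing divisor. The local monodromies are unipotent, so $V$ has a canonical extension on which the Hodge metric and its inverse grow at most like a power of the logarithm of the distance to the boundary \cite{c-k-s}. Let $\wt Y$ be a resolution of the closure of $Y$. Choose it with a simple normal crossing divisor $D=\sum D_i$ which contains the exceptional locus and everything not lying over $M^0$.

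By the logarithmic growth, the plurisubharmonic local weights of $Q$ extend across the boundary. So $c_1(Q)$ contains a closed positive current on $\wt Y$ which is smooth and positive definite on an open set. By Boucksom's theorem \cite{boucksom}, a line bundle with this property is big.

\subsection{A subharmonic function}
Let $\mathcal L$ be an ample line bundle on $\wt Y$ with a positively curved metric. Let $s_i$ define $D_i$, with $|s_i|\le1/3$, and put $|s_D|=\prod|s_i|$. By Kodaira's lemma, for some $k\geq1$ there is a non-zero section $s$ of $Q^k\otimes\mathcal L^{-1}$ which vanishes on $D$. Lift $B$ to $\wt Y$ and define on $B$ the function
$$
\psi=\log|s(e^{\otimes k})|^2-\epsilon\sum_i\log\log|s_i|^{-2}.
$$
It is not identically $-\infty$, since $B$ is Zariski dense in $\wt Y$. The vanishing of $s$ on $D$ absorbs the logarithmic growth of the Hodge metric, so \eqref{eq-e} gives
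\begin{equation}\label{eq-psi}
\psi\le k\log W+\log|s_D|+C.
\end{equation}
For small $\epsilon>0$ the function $\psi$ is subharmonic, and $i\partial\bar\partial\psi$ dominates a metric of Poincar\'e type on $\wt Y\setminus D$. The Teichm\"uller metric is the Kobayashi metric of $\T$. So by the Schwarz lemma on punctured polydiscs, $i\partial\bar\partial\psi$ dominates a positive multiple of the squared Teichm\"uller metric.

\subsection{Constructing the chain}
Let $X_n\in B$ with $\psi(X_n)>-\infty$. The Bers embedding based at $X_n$, followed by a linear map, gives a holomorphic map $\beta$ from $\T$ to a Euclidean space such that $\beta(X_n)=0$, $|\beta|\le C$, and $|\beta|\ge c$ on the unit sphere around $X_n$. The constants depend only on the genus. By the Schwarz lemma, $\psi-c'|\beta|^2$ is strictly subharmonic on $B$ for a uniform $c'>0$.

The part of $B$ over the closed unit ball is compact. By the maximum principle there is $X_{n+1}\in B$ with
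$$
d_\T(X_n,X_{n+1})=1,\qquad\psi(X_{n+1})\ge\psi(X_n)+c'c^2.
$$
Iterating, we get a sequence along which $\psi$ grows at least linearly. By \eqref{eq-psi}, $W(X_n)$ grows exponentially. Since $W(X_n)\le e^{Cn}$, the same inequality gives $|s_D|\ge e^{-Cn}$ at $X_n$. The coordinates of $M^0$ are rational functions on $\wt Y$ with poles in $D$, so $\|m_n\|\le e^{Cn}$. \qed

\section{Estimates for harmonic maps}\label{sec-harm}

We turn to Proposition \ref{prop-poly}. Fix a chain, and represent the $X_i$ by hyperbolic metrics on $\Sigma$ so that consecutive metrics are uniformly bi-Lipschitz \cite{d-e}. Let $h_i:\wt X_i\to\Ho$ be the equivariant harmonic maps. We identify $\Ho$ with the space of Hermitian metrics of determinant one on $\C^2$, so equivariant maps are metrics on the flat bundle.

It suffices to bound $W=W(X_n)$ for those $n\ge2$ for which $W\ge1$ and $W\ge W(X_i)$ for all $i\le n$. We write $O^*(u)$ for a quantity bounded by $n^Ku$, with $K$ independent of $n$. A quantity is \emph{tame} if it is at most $\exp(O^*(\sqrt W))$. Note that $e^{Cn}$ is tame.

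Let $i\le n$. Since $\|m_i\|\le e^{Cn}$, the surface $X_i$ is at distance at least $e^{-Cn}$ from the Deligne-Mumford boundary. So its injectivity radius is at least $c/n$ (see \cite{wolpert}), and its diameter is at most $C\log n$. By the Bochner formula and the mean value inequality, $h_i$ is $O^*(\sqrt W)$-Lipschitz. We also recall that
\begin{equation}\label{eq-area}
\operatorname{area}(h_i)\le2\pi|\chi(\Sigma)|.
\end{equation}
Indeed, the graph of $h_i$ in the product of $\Ho$ with a small multiple of the hyperbolic metric is a harmonic immersion, so its curvature is at most the sectional curvature of its tangent plane. Apply the Gauss-Bonnet theorem and let the multiple tend to zero.

\subsection{Consequences of discreteness}
If $a,b\in\Lambda$ do not commute, then $|\det(ab-ba)|=|\tr[a,b]-2|\ge c$, because $\Lambda$ is cocompact and torsion free. The polynomial $\det(ab-ba)$ vanishes on pairs of upper triangular matrices. So if the entries of $a$ and $b$ in some basis are at most $\tau$, then
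\begin{equation}\label{eq-comm}
|a_{21}|+|b_{21}|\ge c\,\tau^{-3}.
\end{equation}
At every point of $X_i$ the fundamental group is generated by loops of length at most $C\log n$, and two of them have non-commuting images. We call these images a \emph{short pair}.

For equivariant maps $h,h'$, let $\mathrm{Vol}(h,h')$ be the signed hyperbolic volume of an equivariant homotopy between them, computed over $\Sigma\times[0,1]$. It does not depend on the homotopy, and it is additive under concatenation.

\begin{lemma}\label{lemma-step}
For $i<n$, both $\sup d(h_i,h_{i+1})$ and $\mathrm{Vol}(h_i,h_{i+1})$ are $O^*(\sqrt W)$.
\end{lemma}

\begin{proof}
A short pair $a,b$ at $p$ has tame norm for both $h_i(p)$ and $h_{i+1}(p)$. In a suitable $h_i(p)$-orthonormal basis we have $h_{i+1}(p)=\mathrm{diag}(e^{-d},e^d)$, where $d$ is the distance between the two points. Then $e^d|a_{21}|$ and $e^d|b_{21}|$ are tame, and so is $e^d$ by \eqref{eq-comm}.

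Cut $X_i$ into embedded Voronoi cells, with edges of total length $O^*(1)$, and use the geodesic homotopy. The volume form of $\Ho$ has a bounded primitive. By Stokes' theorem on each cell, the volume is bounded by a multiple of the sum of the areas of $h_i$, of $h_{i+1}$, and of the ruled surfaces over the edges. A normal Jacobi field $J$ along a segment of length $d$ in $\Ho$ satisfies $\int|J|\le|J(0)|+|J(d)|$. So the area of each ruled surface is at most the sum of the lengths of the two images of the edge. Now use \eqref{eq-area} and the Lipschitz bound.
\end{proof}

\begin{lemma}\label{lemma-wronski}
Let $\Psi$ be a holomorphic section of $E_{X_n}$ with $\sup|\Psi|_{h_n}=1$, and let $w=\det(\Psi,d\Psi)$. Then $1/\sup|w|$ is tame, where $|w|$ is the hyperbolic norm.
\end{lemma}

\begin{proof}
We may assume that $\sup|w|\le1$. Identify $\wt X_n$ with the unit disc so that $|\Psi|_{h_n}$ is largest at $0$. Write $\Psi=(u_1,u_2)$ in an $h_n(0)$-orthonormal basis with $\Psi(0)=(1,0)$. Let $L=O^*(\sqrt W)$, $L\ge2$, be a Lipschitz constant for $h_n$. Then $|\Psi(p)|\le e^{Ld(0,p)}$. On the disc of radius $c/L$ we therefore have $|u_1|\ge1/2$, and the identity $d(u_2/u_1)=w/u_1^2$ gives $|u_2|\le C\sup|w|$ there.

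Let $a,b$ be a short pair at $0$, given by loops of length at most $r\le C\log n$. Apply the three circles theorem to $u_2$, with the small disc and the hyperbolic discs of radii $r$ and $r+1$. On the disc of radius $r$ it gives
$$
|u_2|\le(C\sup|w|)^\theta e^{L(r+1)},\qquad\theta\ge\frac{c\,e^{-r}}{\log L}\ge n^{-K},
$$
where we used $\log L\le Cn$. By equivariance, $a_{21}$ and $b_{21}$ are values of $u_2$ on this disc. The lemma follows from \eqref{eq-comm}.
\end{proof}

\subsection{Energy minus volume}
A point of $\wh B$ defines the metric $k$ for which $(\Psi_1,\Psi_2)$ is orthonormal.

\begin{lemma}\label{lemma-action}
For every such metric $k$ on $X_n$ we have
$$
W\le O^*(\sqrt W)+C\sup d(h_n,k).
$$
\end{lemma}

\begin{proof}
Given a metric $h$, write the flat connection as $D+\Xi$, with $D$ unitary and $\Xi$ self-adjoint. We normalise the energy as $\mathcal E(X,h)=\int\tr(\Xi\wedge*\Xi)$. The Chern connection of $(E_X,h)$ is $D-i*\Xi$, and its curvature $F_h$ satisfies
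$$
iF_h=D*\Xi-2i\,\Xi\wedge\Xi.
$$
For a variation $\sigma=h^{-1}\delta h$, the variation of the energy is $\int\tr(\sigma D*\Xi)$, and the variation of the volume is a constant multiple of $\int i\tr(\sigma\,\Xi\wedge\Xi)$. So for a universal real constant $c_0$, the functional
$$
I(X,h)=\mathcal E(X,h)-c_0\mathrm{Vol}(h_1,h)
$$
has variation $\int\tr(\sigma\,iF_h)$. In other words, $I(X,\cdot)$ is the Donaldson functional of $E_X$, and it is convex along geodesic homotopies \cite{donaldson}.

We claim that $I(X,k)$ is constant on $\wh B$. The metric $k$ has $F_k=0$, so it is a critical point of $I(X,\cdot)$, and only the variation of $X$ contributes. That variation is a multiple of the real part of the pairing of the Beltrami differential with the Hopf differential $\frac14\tr A^2$ of $k$. So it is a multiple of $\mathrm{Re}\,\lambda$, which vanishes on $\wh B$ by \eqref{eq-basic}.

By convexity, $I(X_n,h_n)-I(X_n,k)$ is at most the derivative of $I$ at the endpoint $h_n$ of the geodesic homotopy from $k$. As $h_n$ is harmonic, only the volume contributes, and the derivative is at most $C\operatorname{area}(h_n)\sup d(h_n,k)$. The lemma follows from \eqref{eq-area} and Lemma \ref{lemma-step}.
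\end{proof}

\section{Proof of Proposition \ref{prop-poly}}\label{sec-poly}

It remains to show that the system on $X_n$ has tame size. We continue with the notation of Section \ref{subsec-Z}. After a small perturbation of the chain, the systems on all $X_n$ lie in $Z^0$. Unless stated otherwise, norms and distances on the fibres over $M^0$ refer to the Fubini-Study metric. We use repeatedly that an increasing semialgebraic function $[2,\infty)\to\R$ is bounded by a power of its argument (see \cite{b-c-r}).

\subsection{The Wronskian frame}
Let $z=(m,A)\in Z^0$, with underlying curve $X$. Since $A$ is irreducible, the form $A_{21}=\det(\Psi_1,d\Psi_1)$ is not zero. Let $\Bad(z)\subset X$ consist of the zeros of $A_{21}$ and the zeros and poles of $dx$. Its cardinality is bounded. Let $X_z(r)$ be the set of points at distance at least $r$ from it. Away from $\Bad(z)$ we have a frame $\Phi$ of the flat bundle and a connection matrix $\Theta$, given by
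$$
\Phi=\Big(\Psi_1,\frac{d\Psi_1}{dx}\Big),\qquad\frac{d\Phi}{dx}=\Phi\,\Theta.
$$
The matrix $\Theta$ is a rational function of $z$ and of the point of $X$, and it does not change when $\Psi_1$ is multiplied by a constant. For $v\in T_zZ^0$, let $\delta_v\Theta$ be its derivative at fixed $x$. On $X\setminus\Bad(z)$ the class $d\RH(v)$ is represented, up to sign, by
\begin{equation}\label{eq-rep}
\Phi\,(\delta_v\Theta)\,\Phi^{-1}dx.
\end{equation}

\begin{definition}
For $R\ge2$, let $Z(R)$ be the set of $z=(m,A)\in Z^0$ with $\|m\|\le R$ for which there is $r\in[1/R,1]$ such that $X_z(2r)\ne\emptyset$ and
$$
\sup_{X_z(r)}|\Theta|\le R,\qquad|\lambda(v)|\le R\sup_{X_z(r)}|\delta_v\Theta|\quad\text{for all }v\in T_zZ^0.
$$
Put $\nu(z)=\inf_{g\in G}\sup_X|\Ad_gA|$.
\end{definition}

\begin{lemma}\label{lemma-loj}
There is $K$ such that $\nu\le R^K$ on $Z(R)$ for every $R\ge2$.
\end{lemma}

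\begin{proof}
The sets $Z(R)$ increase with $R$, and they and the function $\nu$ are semialgebraic. So it suffices to show that $\nu$ is bounded on each $Z(R)$. Suppose not. By curve selection there is an arc $z(u)\in Z(R)$, $0<u<\epsilon$, along which $\nu\to\infty$ as $u\to0$, and whose coordinates are convergent Laurent series in $u$ with finite polar part. We may assume that $r(u)$ and a point $p(u)\in X_{z(u)}(2r(u))$ converge. Extend $z(u)$ to small complex $u\ne0$. As $m(u)$ is bounded, the curves $X_u$ form a smooth family over the whole disc.

On this family $\Theta$ is meromorphic. For $u>0$ it is bounded on a disc of fixed size around $p(u)$, so it has no pole along the central fibre. Its poles therefore lie in the closure of the union of the sets $\Bad(z(u))$. This has two consequences. First, the monodromy of $\Theta\,dx$ extends holomorphically to $u=0$, as a family of representations $\pi_1(\Sigma)\to G$. Second, $\partial_u\Theta$ is uniformly bounded on $X_{z(u)}(r(u))$ for $u>0$. So the meromorphic function $\lambda(\partial_u)$ is bounded for $u>0$, and it has no pole at $0$.

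By Lemma \ref{lemma-res}, the flat bundle on the central fibre is holomorphically trivial. A basis of its sections extends to the nearby fibres, so $A(u)$ is conjugate to a family which is holomorphic at $u=0$. This contradicts $\nu\to\infty$.
\end{proof}

\subsection{The system on $X_n$}

\begin{lemma}\label{lemma-tame}
If $z=(m_n,A)$ is a point of $\wh B$ over $X_n$, then $z\in Z(R)$ with $R$ tame.
\end{lemma}

\begin{proof}
The hyperbolic and Fubini-Study metrics on $X_n$ differ by a factor of at most $e^{Cn}$. In one direction this is the Schwarz lemma on coordinate discs of radius $\|m_n\|^{-K}$. For the other, compare the Fubini-Study metric with $\sum|\omega_j|^2$, where the $\omega_j$ are algebraic generators of the Hodge bundle on $M^0$, and apply the mean value inequality to the $\omega_j$.

Represent the functional $\zeta$ of Lemma \ref{lemma-cycle} by a twisted 1-cycle on $\Sigma$, that is, by finitely many paths carrying flat sections of $\Ad\rho$. On $X_n$ the paths have length at most $e^{Cn}$, and by Lemma \ref{lemma-step} the sections have tame $h_n$-norm. Cover the hyperbolic $\delta$-neighbourhood of $\Bad(z)$ by disjoint embedded discs of radius at most $C\delta$, where $\delta=c/n$, and push the paths out to the boundaries of these discs. The lengths and the norms remain tame. The cycle now lies in $X_z(2r)$, where $r=e^{-Cn}$.

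Scale $\Psi_1$ so that $\sup|\Psi_1|_{h_n}=1$, and let $w=\det(\Psi_1,d\Psi_1)$. By semialgebraicity, on $X_z(r)$ the quantities $|dx|^{\pm1}$ and $\sup_X|w|/|w|$ are at most $(\|m_n\|/r)^K$, and $x$ is a coordinate on a disc of radius $(r/\|m_n\|)^K$ around each point. By the Lipschitz bound on $h_n$ and Cauchy's estimates, $\Phi$ and $d\Phi/dx$ have tame $h_n$-norm on $X_z(r)$. Since $\det\Phi=w/dx$, Lemma \ref{lemma-wronski} shows that $\Phi^{-1}$ is tame there too. Hence $\Theta$ is tame on $X_z(r)$.

Finally, by Lemma \ref{lemma-cycle} the number $\pm\lambda(v)$ is the integral of the form \eqref{eq-rep} over our cycle. So $|\lambda(v)|$ is at most a tame multiple of $\sup_{X_z(r)}|\delta_v\Theta|$.
\end{proof}

\subsection{Conclusion of the proof}
By Lemmas \ref{lemma-loj} and \ref{lemma-tame}, we can choose the basis $(\Psi_1,\Psi_2)$ on $X_n$ so that $\sup|A|$ is tame. The Wronskians of $\Psi_1$ and $\Psi_2$ are $A_{21}$ and $-A_{12}$. By Lemma \ref{lemma-wronski}, both sections have tame $h_n$-norm. As they form a $k$-orthonormal frame of determinant one, this means that $\sup d(h_n,k)=O^*(\sqrt W)$. Lemma \ref{lemma-action} now gives $W=O^*(\sqrt W)$, that is, $W\le n^K$. This proves Proposition \ref{prop-poly}, and with it Theorem \ref{thm-fibre}. \qed

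\end{document}
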